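\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\rg}{\rangle}
\newcommand{\ol}{\overline}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\tC}{\mathtt{C}}
\newcommand{\tQ}{\mathtt{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bL}{\mathbf{L}}

\title[Blow-ups of optimal transport maps]{Non-uniqueness of blow-ups for optimal transport maps}
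\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that blow-ups of optimal transport maps between convex domains need not be unique. In every dimension $n\geq4$ this happens for uniform densities and for domains that are exactly conical and strongly oblique near the point, and every continuum in $\bR^{n-3}$ occurs as a set of blow-ups. Uniqueness holds when one cone is real analytic and the other is smooth. We also show that the tangent cones do not determine pointwise $C^{1,1}$ regularity, even for polytopes in $\bR^3$.
\end{abstract}
\maketitle

\section{Introduction}

Optimal transport between convex domains leads to a natural boundary value problem for the Monge-Amp\`ere equation. Let $\Omega,\Omega'\subset\bR^n$ be bounded convex domains of equal volume. By Brenier \cite{Brenier} and Caffarelli \cite{Caf1}, the optimal map between their Lebesgue measures for the quadratic cost is the gradient of a strictly convex function $u\in C^{1,\delta}(\ol\Omega)$ with
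\begin{equation}\label{eqn:OT}
\det D^2u=1,\qquad \nabla u(\Omega)=\Omega'.
\end{equation}
If the boundaries are regular, then $u\in C^{2,\alpha}(\ol\Omega)$ \cite{Caf2,Urbas,CLW,CT}. For arbitrary convex domains $u\in C^{1,1-\eps}(\ol\Omega)$, as shown by Savin-Yu \cite{SY} in the plane and by Collins-Tong \cite{CT} in all dimensions. The next problem is to describe $u$ to second order at a corner.

Suppose that $0\in\p\Omega\cap\p\Omega'$, $u(0)=0$ and $\nabla u(0)=0$, and let $\tC,\tC'$ be the tangent cones of the domains at the origin. We call $u$ \emph{round} if $C^{-1}|x|^2\leq u\leq C|x|^2$. This is the notion of pointwise $C^{1,1}$ regularity used in \cite{CFT2}. A \emph{blow-up} is a limit of $u_\rho(x)=\rho^{-2}u(\rho x)$ along a sequence $\rho\to0$. By the monotonicity formula of \cite{CT}, every blow-up of a round solution is a homogeneous optimal transport potential:
\begin{equation}\label{eqn:HOT}
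\det D^2\varphi=1,\qquad \nabla\varphi(\tC)=\tC',\qquad \varphi(\rho x)=\rho^2\varphi(x).
\end{equation}

Collins-Firester-Tong \cite{CFT1} solved \eqref{eqn:HOT} under the following condition, which also forces roundness \cite{CT}.

\begin{defn}
The pair $(\tC,\tC')$ is \emph{strongly oblique} if $\la x,y\rg>0$ for all non-zero $x\in\ol\tC$ and $y\in\ol{\tC'}$.
\end{defn}

In \cite{CFT2} the same authors extended the existence theory by min-max methods, and proposed a program for reading off the behavior of $u$ from the pair $(\tC,\tC')$. They expect every round solution to have an expansion $u=\varphi+o(|x|^2)$, that is, a unique blow-up \cite[Section 2.2]{CFT2}. They also ask whether the geometry decides roundness \cite[Question 1.1]{CFT2}. They construct pairs with two isolated solutions of \eqref{eqn:HOT}, but this does not bear on the expansion, since the blow-ups of a round solution form a connected set.

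Our main result is that the expansion can fail, even when the densities are constant, the domains are exactly conical, and the cones are strongly oblique.

\begin{theorem}\label{thm:main}
Let $n\geq4$, $k\geq5$ and $\eps>0$, and let $\Gamma\subset\bR^{n-3}$ be non-empty, compact and connected. There are strongly oblique cones $\tC$ of class $C^\infty$ and $\tC'$ of class $C^k$ in $\bR^n$, and bounded convex domains $\Omega,\Omega'$ that agree with them near the origin, such that the solution of \eqref{eqn:OT} has these properties:
\begin{itemize}
\item[(i)] $\nabla u(0)=0$ and $|D^2u-I|\leq\eps$ in $\Omega$;
\item[(ii)] the set of blow-ups of $u$ at the origin is homeomorphic to $\Gamma$;
\item[(iii)] each blow-up is linearly equivalent to at most countably many others.
\end{itemize}
\end{theorem}

So a bi-Lipschitz optimal map can have uncountably many tangent maps at one point that are distinct even modulo $\mathrm{GL}(n)$. Our second result shows that this requires \emph{both} cones to be non-analytic.

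\begin{theorem}\label{thm:analytic}
Let $n\geq2$. Suppose that $\Omega,\Omega'$ agree near the origin with pointed cones of class $C^5$, one of which is real analytic. If $u$ is round, then $u=\varphi+o(|x|^2)$ for a solution $\varphi$ of \eqref{eqn:HOT}.
\end{theorem}

Our third result is that roundness is not a local property of the domains.

\begin{theorem}\label{thm:polytope}
Let $\tC=\{x\in\bR^3_+:x_3<x_1+x_2\}$ and
\[
\Omega=\tC\cap\{x_1<j,\ x_2<1/j,\ x_3<1\},\qquad \Omega'=\tC\cap\{x_1<1/j,\ x_2<j,\ x_3<1\}.
\]
For all large $j$, the solution of \eqref{eqn:OT} has $\nabla u(0)=0$ and is not round.
\end{theorem}

The optimal map from $\Omega$ to itself is the identity, and it has the same pair of tangent cones. Hence no criterion involving only the tangent cones can answer \cite[Question 1.1]{CFT2}. It is suggested in \cite{CFT2} that non-local behavior may come from cones whose $\mathrm{SL}(n)$-orbit is not locally closed. Here it occurs for a polyhedral cone.

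\begin{remark}
We do not know whether Theorem~\ref{thm:main} has an analogue for $n=3$, or whether both cones can be taken $C^\infty$.
\end{remark}

We now describe the strategy. Near a homogeneous solution, a Lyapunov-Schmidt reduction gives a function $F$ on a finite dimensional space of Jacobi fields. As $\rho\to0$, the rescalings $u_\rho$ approximately follow the gradient flow of $F$. If $F$ is analytic the flow converges, and Theorem~\ref{thm:analytic} follows by the method of Simon \cite{Simon}. Smooth gradient flows need not converge \cite{PdM}. White \cite{White} used this to construct harmonic maps with non-unique tangent maps, by building a suitable function into the target manifold. Pol\'a\v cik-Rybakowski \cite{PR} obtained non-convergent solutions of heat equations by choosing the nonlinearity.

Here the equation is fixed, and only the cones can be chosen. The derivative of $F$ with respect to $\tC$ is an integral operator. When both cones are smooth it is infinitely smoothing, so it has no useful inverse. The new idea is to place a weak singularity on one ray of $\tC'$. The preimage of this ray moves along $\p\tC$ as the Jacobi field varies, and this makes the operator an elliptic pseudodifferential operator. A Nash-Moser iteration then lets us prescribe $F$ on a small ball.

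Section~\ref{sec:prelim} sets up the reduction. Section~\ref{sec:analytic} proves Theorem~\ref{thm:analytic}. Section~\ref{sec:prescribe} shows how to prescribe $F$, and Section~\ref{sec:main} deduces Theorem~\ref{thm:main}. Section~\ref{sec:polytope} proves Theorem~\ref{thm:polytope}.

\section{Preliminaries and the reduced energy}\label{sec:prelim}

We use the following conventions.
\begin{itemize}
\item Cones are open, convex and pointed. A cone is $C^k$, or analytic, if its boundary is so away from the origin.
\item $\varphi^*$ is the Legendre transform. If $\varphi$ is $2$-homogeneous, then $\varphi^*(\nabla\varphi)=\varphi$.
\item $A\lesssim B$ means $A\leq CB$, with $C$ depending only on data already fixed.
\end{itemize}
The following facts about \eqref{eqn:OT} are used only for Theorems~\ref{thm:analytic} and~\ref{thm:polytope}.
\begin{itemize}
\item[(F1)] The function $\Theta(\rho)=\rho^{-n}|\{x\in\Omega:\la x,\nabla u\rg\leq\rho^2\}|$ is non-increasing \cite[Theorem 3.1]{CT}.
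\item[(F2)] If $u$ is round, every sequence $\rho\to0$ has a subsequence along which $u_\rho$ converges to a solution $\varphi$ of \eqref{eqn:HOT}, and $|\{\varphi\leq\frac12\}|=\Theta(0+)$ \cite[Theorem 4.1]{CT}.
\item[(F3)] If moreover the domains agree near $0$ with $C^5$ cones, then $u_\rho$ is bounded in $C^{4,1/2}(\ol\tC\cap\{1\leq|x|\leq2\})$ as $\rho\to0$. This is the boundary $C^{2,\alpha}$ estimate of \cite{CLW,CT}, whose proof is local, followed by Schauder theory.
\end{itemize}

\subsection{The equation on a cylinder}
Fix $C^5$ cones $\tC_0,\tC_0'$ and a \emph{reference solution} $\varphi\in C^{4,1/2}_{\rm loc}(\ol{\tC_0}\setminus\{0\})$ of \eqref{eqn:HOT} between them. Put
\[
r=\sqrt{2\varphi},\qquad t=-\log r,\qquad P=\ol{\tC_0}\cap\{r=1\},
\]
so that $\ol{\tC_0}\setminus\{0\}=\bR\times P$. The metric $D^2\varphi$ is a cone metric $dr^2+r^2g_P$. Its volume form is $dx$ and its Laplacian is $\varphi^{ij}\p_{ij}$. Let $\phi=(\phi_1,\dots,\phi_m)$ be an $L^2(P)$-orthonormal basis of the \emph{Jacobi fields}, the solutions of
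\[
(\Delta_P+2n)W=0,\qquad \p_\nu W=0 .
\]
Fix functions $\psi=(\psi_1,\dots,\psi_m)$, as regular as $P$ and supported in its interior, with $\int_P\phi_i\psi_j=\delta_{ij}$. Write $[W]=\int_PW\psi\in\bR^m$.

We describe a nearby pair $(\tC,\tC')$ by two objects. The first is a $1$-homogeneous diffeomorphism $\Phi:\ol{\tC_0}\setminus\{0\}\to\ol\tC\setminus\{0\}$, equal to the identity near the support of $\psi$. The second is a $0$-homogeneous defining function $\varrho$ of $\tC'$. The pair is \emph{$\eps$-close} if, in $C^5$ on the unit sphere, these lie within $\eps^2$ of the identity and of a fixed defining function $\varrho_0$ of $\tC_0'$. For a function $u$ on $\tC$ write
\[
u\circ\Phi=r^2(\tfrac12+V),\qquad \cM(V)=(1+2V)^{-\frac n2-1}(\det D^2u-1)\circ\Phi,\qquad \cB(V)=\varrho(\nabla u)\circ\Phi ,
\]
where $\cB$ is taken on $\bR\times\p P$. Both operators commute with translations in $t$.

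Differentiating $\varrho_0(\nabla\varphi)=0$ along $\p\tC_0$ shows that $\nabla\varrho_0(\nabla\varphi)$ is normal to $\p\tC_0$ for the metric $D^2\varphi$. So, after dividing $\cB$ by a fixed non-vanishing function, the linearization of $(\cM,\cB)$ at the reference solution is
\[
\bL V=\big(V_{tt}-(n+2)V_t+\Delta_PV+2nV,\ \p_\nu V\big).
\]
Define $\cN$ by $(\cM,\cB)=\bL-\cN$. Let $\|\cdot\|_t$ be the norm on $[t-1,t+1]\times P$ of $C^{3,1/2}$ for functions, and of $C^{1,1/2}\times C^{2,1/2}$ for pairs of interior and boundary data. For an $\eps$-close pair and $\|V\|_t,\|V'\|_t\lesssim\eps$, we have
\begin{equation}\label{eqn:N}
\|\cN(V)\|_t\lesssim\eps^2,\qquad \|\cN(V)-\cN(V')\|_t\lesssim\eps\|V-V'\|_t .
\end{equation}
Throughout, $\eps$ is small in terms of the reference solution.

\subsection{The reduced energy}
By the Fredholm alternative, the map
\[
(W,\lambda)\mapsto\big((\Delta_P+2n)W-\lambda\cdot\psi,\ \p_\nu W,\ [W]\big)
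\]
is an isomorphism. So for $|s|\leq\eps$ there is a unique small pair $(\Psi(s),\lambda(s))\in C^{3,1/2}(P)\times\bR^m$ with
\begin{equation}\label{eqn:LS}
\cM(\Psi)=\lambda\cdot\psi,\qquad \cB(\Psi)=0,\qquad [\Psi]=s,
\end{equation}
and $\Psi(s)=s\cdot\phi+O(\eps^2)$. Let $\varphi_s$ be the corresponding $2$-homogeneous function on $\tC$. Its gradient is injective and sends $\p\tC$ into $\p\tC'$. By invariance of domain and connectedness, it maps $\p\tC$ onto $\p\tC'$, and hence $\tC$ onto $\tC'$. Define the \emph{reduced energy}
\[
F(s)=c_n^{-1}\cE(\varphi_s),\qquad \cE(\varphi_s)=\int_\tC e^{-\varphi_s}+\int_{\tC'}e^{-\varphi_s^*},\qquad c_n=\int_0^\infty r^{n+1}e^{-r^2/2}dr .
\]
The functional $\cE$ is a variant of the conical Mahler volume of \cite{CFT2}.

\begin{lem}\label{lem:F}
We have $\nabla F=\lambda$. If $\p\tC$ moves with outward normal velocity $\dot\nu$ while $s$ and $\tC'$ are fixed, then $\dot F=c_n^{-1}\int_{\p\tC}e^{-\varphi_s}\dot\nu$. If $\varrho$ is analytic, so is $F$.
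\end{lem}
\begin{proof}
Vary $s$ and $\tC$, and let $\dot\varphi$ be the variation of $\varphi_s$. The variation of $\varphi_s^*$ is $-\dot\varphi\circ\nabla\varphi_s^*$. Changing variables by $\nabla\varphi_s$ and integrating in $r$, we get
\[
\dot\cE=\int_\tC(\det D^2\varphi_s-1)\,\dot\varphi\,e^{-\varphi_s}+\int_{\p\tC}e^{-\varphi_s}\dot\nu=c_n\,\lambda\cdot\dot s+\int_{\p\tC}e^{-\varphi_s}\dot\nu .
\]
If $\varrho$ is analytic, then $\cM$ and $\cB$ are analytic maps of H\"older spaces. So $\lambda$ is analytic, by the analytic implicit function theorem.
\end{proof}

\subsection{Motion along the Jacobi fields}
Put $\|W\|_{*,t_1}=\sup_te^{-\gamma|t-t_1|}\|W\|_t$.

\begin{lem}\label{lem:linear}
For small $\gamma>0$, the map $W\mapsto(\bL W,[W(t_1)])$ is an isomorphism for the norms $\|\cdot\|_{*,t_1}$, with bounds independent of $t_1$.
\end{lem}
\begin{proof}
Subtract a function with the given Neumann data, and expand in Neumann eigenfunctions of $P$. An eigenvalue $\Lambda\geq0$ gives the characteristic equation $\kappa^2-(n+2)\kappa+2n-\Lambda=0$. Its roots are real, and zero is a root only if $\Lambda=2n$. Take $\gamma$ smaller than the modulus of every non-zero root. Orthogonally to the Jacobi fields, the Green's function decays in $L^2(P)$ at a rate greater than $\gamma$. Along the Jacobi fields the equation is $\ddot w-(n+2)\dot w=f$, whose solution in the weighted space is unique up to a constant. This constant is fixed by $[W(t_1)]$. Schauder estimates give the H\"older bounds.
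\end{proof}

For $V$ on the cylinder write $s(t)=[V(t)]$. Part (ii) below is a center manifold construction, in the spirit of \cite{Mielke}.

\begin{prop}\label{prop:flow}
Let the pair be $\eps$-close.
\begin{itemize}
\item[(i)] Suppose that $\bL V=\cN(V)$ and $\|V\|_t+|s(t)|\leq\eps$ for $t\in[t_-,t_+]$. Then on $[t_-+3,t_+-3]$,
\begin{equation}\label{eqn:flow}
|(n+2)\dot s-\nabla F(s)|\leq\tfrac12|\nabla F(s)|+h(t),\qquad h(t)=C\big(e^{-\gamma(t-t_-)}+e^{-\gamma(t_+-t)}\big).
\end{equation}
\item[(ii)] For $|s_0|<\eps/2$ there is a function $V$ on $\bR\times P$ with $s(0)=s_0$ and the following property. At every time $t$ with $|s(t)|<\eps/2$, the equation $\bL V=\cN(V)$ holds, \eqref{eqn:flow} holds with $h=0$, and $\|V-\Psi(s(t))\|_t\lesssim|\nabla F(s(t))|$.
\end{itemize}
\end{prop}
\begin{proof}
We start with (ii). Let $\pi_1:\bR^m\to B_1$ be smooth, compactly supported and equal to the identity on $B_{1/2}$. Put
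\[
\hat\cN(V)=\cN\big(V+(\eps\pi_1(s/\eps)-s)\cdot\phi\big),\qquad s=s(\cdot).
\]
Let $\mathcal S$ be the set of $V$ such that $\|V-s(t_1)\cdot\phi\|_{t_1}\leq\eps$ for every $t_1$. For $V\in\mathcal S$ the derivatives of $s/\eps$ are bounded in $C^{2,1/2}$. So $\hat\cN$ satisfies \eqref{eqn:N} on all of $\mathcal S$.

Given $V\in\mathcal S$, solve $\bL V'=\hat\cN(V)$ with $[V'(0)]=s_0$. Applying Lemma~\ref{lem:linear} to $V'-[V'(t_1)]\cdot\phi$ shows that its norm $\|\cdot\|_{t_1}$ is $O(\eps^2)$ for every $t_1$. Hence $V'\in\mathcal S$. The map $V\mapsto V'$ is a contraction for $\|\cdot\|_{*,0}$, and we let $V$ be its fixed point. At times when $|s|<\eps/2$ we have $\hat\cN(V)=\cN(V)$.

Fix such a time $t_1$, and put $s_1=s(t_1)$, $\lambda=\nabla F(s_1)$ and $W=V-\Psi(s_1)$. Since $\Psi(s_1)\in\mathcal S$ is not affected by the truncation,
\[
\bL W=-(\lambda\cdot\psi,0)+\hat\cN(V)-\hat\cN(\Psi(s_1)),\qquad [W(t_1)]=0 .
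\]
The solution of $\bL W_0=-(\lambda\cdot\psi,0)$ with $[W_0(t_1)]=0$ is
\[
W_0=\frac{t-t_1}{n+2}\,\lambda\cdot\phi+Z,\qquad(\Delta_P+2n)Z=\lambda\cdot(\phi-\psi),\quad\p_\nu Z=0,\quad[Z]=0,
\]
with $Z$ independent of $t$. Lemma~\ref{lem:linear} gives $\|W-W_0\|_{*,t_1}\lesssim\eps\|W\|_{*,t_1}$. Therefore $\|W\|_{*,t_1}\lesssim|\lambda|$, and
\[
\dot s(t_1)=[W_t(t_1)]=\lambda/(n+2)+O(\eps|\lambda|).
\]

For (i), run the same comparison with $\cN$ in place of $\hat\cN$, after multiplying $W$ by a cutoff that is supported in $(t_-,t_+)$ and equals $1$ on $[t_-+1,t_+-1]$. The additional terms are bounded and vanish on $[t_-+1,t_+-1]$. Their weighted norm is thus $O(e^{-\gamma(t_1-t_-)}+e^{-\gamma(t_+-t_1)})$.
\end{proof}

\section{Uniqueness for analytic cones}\label{sec:analytic}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Passing to the Legendre transform if necessary, assume that $\tC'$ is analytic. Take a blow-up $\varphi$ as the reference solution, with $\Phi=\mathrm{id}$ and $\varrho$ analytic. By (F2) and (F3), the translates $V(t+\cdot)$ are precompact in $C^{3,1/2}_{\rm loc}$ as $t\to\infty$. Their limits are independent of $t$, and all have the same energy $\cE$. By Lemma~\ref{lem:F} and the \L ojasiewicz inequality \cite{Loj}, there is $\vartheta\in(0,\frac12]$ with
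\[
|F(s)-F(0)|^{1-\vartheta}\lesssim|\nabla F(s)|\qquad\text{for }|s|\leq\eps .
\]

Suppose that $\varphi$ is not the only blow-up. For some $0<\delta\ll\eps$ there are then intervals $[a_j,b_j]$ tending to infinity on which $\|V\|_t\leq\delta$, with $\|V\|_{a_j}\to0$ and $\|V\|_{b_j}=\delta$. Since all limits are independent of $t$, we have $\|V\|_t\leq2\delta$ on $[t_-,t_+]=[a_j-T_j,b_j+T_j]$ for some $T_j\to\infty$. Along a subsequence, $V(b_j+\cdot)$ converges to some $\Psi(s_\infty)$ of norm $\delta$. Thus $s_\infty\neq0$, while $F(s_\infty)=F(0)$.

Let $t_*$ be the midpoint of $[t_-,t_+]$, and put
\[
G(t)=F(s(t))-F(0)+\frac2{n+2}\int_{t_*}^th^2 .
\]
By \eqref{eqn:flow}, $(n+2)\dot G\geq\frac14|\nabla F|^2+h^2$. Also $|\int_{t_*}^th^2|\lesssim h(t)^2$, so $|G|^{1-\vartheta}\lesssim|\nabla F|+h$. The function $G$ is strictly increasing, and where $G\neq0$,
\[
\frac d{dt}\big(\operatorname{sgn}(G)|G|^\vartheta\big)\gtrsim|\nabla F|+h\gtrsim|\dot s| .
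\]
Hence $|s(b_j)-s(a_j)|\lesssim|G(a_j)|^\vartheta+|G(b_j)|^\vartheta\to0$. This gives $s_\infty=0$, a contradiction.
\end{proof}

\section{Prescribing the reduced energy}\label{sec:prescribe}

The following result is the core of the paper.

\begin{theorem}\label{thm:prescribe}
Let $n\geq3$, $m=n-2$ and $k\geq5$. There is a cone $\tQ_0$ for which the reference solution $\frac12|x|^2$ on $(\tQ_0,\tQ_0)$ has exactly $m$ independent Jacobi fields, and for which the following holds. For every $f\in C^\infty(\bR^m)$ and every small $\eps$, there are an $\eps$-close strongly oblique pair $(\tC,\tC')$ and constants $c_0\in\bR$, $c_1>0$, $\rho\in(0,\eps/2)$ with
\[
F(s)=c_0+c_1f(s/\rho)\qquad\text{for }|s|\leq\rho .
\]
The cone $\tC$ is $C^\infty$. The cone $\tC'$ is $C^k$, and has countably many linear automorphisms modulo scalars.
\end{theorem}

\begin{remark}
Taking $f=0$ gives, for every $n\geq3$, an $(n-2)$-parameter family of solutions of \eqref{eqn:HOT} between strongly oblique cones with no continuous symmetry other than scaling.
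\end{remark}

\subsection{The model cones}
Write $x=(x_0,x',x_{m+1})\in\bR\times\bR^m\times\bR$. For $a\geq1$ put $z=(x',\sqrt a\,x_{m+1})$ and $\omega=z/|z|=(\omega',\omega_{m+1})\in\bS^m$. For a function $\eta$ on $\bS^m$ that is small in $C^2$, define the convex cone
\[
\tQ_\eta=\{x:|z|<e^{\eta(\omega)}x_0\},\qquad\text{with defining function }\log(|z|/x_0)-\eta(\omega).
\]
The reference solution is $\frac12|x|^2$ on $(\tQ_0,\tQ_0)$, and we take $\psi$ supported in $\{|z|<x_0/2\}$. We identify $\p P$ with $\bS^m$ by $\omega$. On the northern hemisphere we use the coordinate $\zeta=\omega'$, centered at the pole $o$, and we put $O_c=\{|\zeta|<c\}$.

For $v\in\bR^m$ let
\[
\varphi^v=\big(\sqrt{1+|v|^2}\,x_0+v\cdot x'\big)^2+\tfrac12\big(-x_0^2+|x'|^2+x_{m+1}^2\big).
\]
The Hessian of $\varphi^v$ is a Lorentz boost in the variables $(x_0,x')$. So $\varphi^v$ solves \eqref{eqn:HOT} on $(\tQ_0,\tQ_0)$, and $\p_{v_i}\varphi^v=2x_0x_i$ at $v=0$. On $\p\tQ_0\cap\{x_0=1\}$ we have
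\begin{equation}\label{eqn:boost}
\varphi^v=\big(\sqrt{1+|v|^2}+v\cdot\omega'\big)^2-\tfrac12(1-a^{-1})(1-|\omega'|^2).
\end{equation}

\begin{lem}\label{lem:model}
Given $N$, the following hold for all $a>1$ close enough to $1$.
\begin{itemize}
\item[(i)] The Jacobi fields are spanned by $x_0x_1,\dots,x_0x_m$.
\item[(ii)] The functions $\p_v^I(\varphi^v)^{-n/2}|_{v=0}$, $1\leq|I|\leq N$, with $\varphi^v$ given by \eqref{eqn:boost}, are linearly independent on $O_{1/2}$.
\end{itemize}
\end{lem}
\begin{proof}
For $a=1$ the link is a round cap, and we separate variables by the degree $l$ of spherical harmonics on $\bS^m$. For $l=1$ the Jacobi fields $x_0x_i$, $1\leq i\leq m+1$, have a positive radial part. So $2n$ is the lowest eigenvalue for $l=1$, and all eigenvalues for $l\geq2$ are larger. For $l=0$ the only regular candidate is $(n-1)x_0^2-|z|^2$, which fails the Neumann condition. By upper semicontinuity, for $a$ near $1$ the Jacobi fields even in $x_{m+1}$ form a space of dimension at most $m$. It contains $x_0x_1,\dots,x_0x_m$.

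For $a>1$, the function $w=x_0x_{m+1}$ solves $(\Delta_P+2n)w=0$. On $\{x_{m+1}>0\}$ it is positive, and $\p_\nu w$ is a positive multiple of $(a-1)w$. Applying Green's formula to $w$ and the first odd eigenfunction shows that all odd eigenvalues exceed $2n$. This proves (i).

For $a=1$, the function in (ii) is a non-zero multiple of $(\omega')^I$ plus a polynomial of lower degree. So independence holds for $a=1$, and persists for nearby $a$.
\end{proof}

Put $b=k+\frac12$. Fix a function $\theta$ on $\bS^m$, smooth away from $o$, such that:
\begin{itemize}
\item $\theta=|\zeta|^b$ near $o$;
\item $\theta<0$ on the equator $\{\omega_{m+1}=0\}$;
\item $\theta$ vanishes on an open set, and has $n+1$ isolated zeros whose rays in $\p\tQ_0$ are in general position.
\end{itemize}
Our cones will be $\tC=\tQ_\eta$ and $\tC'=\tQ_{\tau\theta}$, with $\tau>0$ small and $\eta$ smooth, small and supported in $O_{1/2}$.

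Such a pair is strongly oblique. Indeed, for boundary points $x,y$ with $x_0=y_0=1$ and directions $\omega,\tilde\omega$,
\[
\la x,y\rg=1+e^{\eta(\omega)+\tau\theta(\tilde\omega)}\big(\omega'\cdot\tilde\omega'+a^{-1}\omega_{m+1}\tilde\omega_{m+1}\big).
\]
The bracket is at least $-1$, with equality only for antipodal points of the equator. Near such points the exponent is negative.

Next, suppose that $e^{tA}$ preserves $\tC'$. The vector field $Ay$ is tangent to an open piece of the quadric $\p\tQ_0$, and hence to all of it. So $e^{tA}$ preserves $\p\tQ_0\cap\p\tC'$, and fixes the $n+1$ isolated rays of this set. Thus $A$ is scalar. The automorphism group of $\tC'$ modulo scalars is therefore discrete, and so countable.

Write $F_\eta$ for the reduced energy of $(\tQ_\eta,\tQ_{\tau\theta})$. Integrating in $x_0$ in Lemma~\ref{lem:F} gives
\begin{equation}\label{eqn:DF}
F_\eta'[\dot\eta](s)=c\int_{\bS^m}\dot\eta\,e^{(m+1)\eta}\,\varphi_s^{-n/2}\,d\omega ,
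\end{equation}
where $c>0$ and $\varphi_s$ is evaluated on $\p\tQ_\eta\cap\{x_0=1\}$.

\subsection{Coordinates centered at the singularity}
Extend $\zeta$ to a boundary chart of $P$ at $o$. For $j\geq0$, let $X^j(P)$ be the space of functions that are locally $C^{j+m+1,1/2}$ away from $o$, and that near $o$ have the form $T+R$, where $T$ is a polynomial of degree at most $j$ and
\[
\sup_{\rho\ \rm small}\ \rho^{-j-\frac12}\|R(\rho\,\cdot)\|_{C^{j+m+1,1/2}(\{1\leq|\zeta|\leq2\})}<\infty .
\]
Define $X^j(\p P)$ in the same way, and give both their natural norms. Put $\mu=b+m+1$. We need three properties.

\begin{itemize}
\item[(X1)] $X^j$ is a Banach algebra with $C^{j+m+2}\subset X^j\subset C^{j,1/2}$, and differentiation maps $X^j$ to $X^{j-1}$. Composition with a smooth function $H$ is a smooth map on $X^j$. This follows from Taylor's formula and the identity $H(T+R)=H(T)+R\int_0^1H'(T+\vartheta R)\,d\vartheta$.
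\item[(X2)] If $W\in C^2(P)$, $(\Delta_P+2n)W\in X^{k-1}$ and $\p_\nu W\in X^k$, then $W\in X^{k+1}$. Indeed $W\in C^{k+1,1/2}$ by Schauder theory. Let $R$ be $W$ minus its Taylor polynomial of degree $k+1$ at $o$. Then $R=O(|\zeta|^{b+1})$, and the interior and boundary data of $R$ have zero polynomial part. Now apply Schauder estimates to $R$ on rescaled half-annuli.
\item[(X3)] If $W\in X^{k+1}(\p P)$ is supported in $O_{1/2}$, then $|\widehat W(\xi)|\lesssim\|W\|(1+|\xi|)^{-\mu}$. To see this, remove a smooth function with the same polynomial part, and split the rest smoothly at $|\zeta|=1/|\xi|$. Estimate the inner piece directly. Integrate the outer piece by parts $k+m+2>\mu$ times.
\end{itemize}

Let $R_\sigma$, for small $\sigma\in\bR^m$, be a smooth family of diffeomorphisms of $\bS^m$ with $R_0=\mathrm{id}$ and $R_\sigma\zeta=\zeta+\sigma$ on $O_{1/2}$. Put $\eta_\sigma=\eta\circ R_\sigma$. In the coordinates $(x_0,z)$ define $\Phi_{\sigma,\eta}:\ol{\tQ_0}\to\ol{\tQ_\eta}$ by
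\[
\Phi_{\sigma,\eta}(x_0,z)=\big(x_0,\ (1-\chi)z+\chi|z|e^{\eta_\sigma(\omega)}R_\sigma\omega\big).
\]
Here $\chi$ is a smooth function of $|z|/x_0$ that vanishes on $[0,\frac12]$ and equals $1$ near $1$. This map depends on $\eta$ only through $\eta_\sigma$. Put $\ell=k+m+3$.

\begin{lem}\label{lem:smooth}
There is a smooth map $\mathcal V$ from a neighborhood of $0$ in $\bR\times\bR^m\times C^\ell(\bS^m)$ to $X^{k+1}(P)$ with the following property. If $V=\mathcal V(\tau,\sigma,\eta_\sigma)$ and $S_\eta(\sigma)=[V]$, then
\[
\varphi_s\circ\Phi_{\sigma,\eta}=r^2(\tfrac12+V)\qquad\text{for }s=S_\eta(\sigma).
\]
When $|\tau|+\|\eta\|_{C^{\ell+1}}$ is small, $S_\eta$ is a diffeomorphism from a fixed ball about $0$ onto a set containing a fixed ball about $0$.
\end{lem}
\begin{proof}
For $V\in X^{k+1}(P)$ define $u$ by $u\circ\Phi_{\sigma,\eta}=r^2(\frac12+V)$. On $\p P$ put $y=\nabla u\circ\Phi_{\sigma,\eta}$, and on $O_{1/2}$ put $Y=\omega'(y)$. Write $\theta=\theta_0+\chi_0|\zeta|^b$, where $\theta_0$ is smooth and $\chi_0$ is a cutoff supported near $o$. Consider the following system for $(V,\lambda)$:
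\begin{align*}
\cM(V)-\lambda\cdot\psi&=0&&\text{in }X^{k-1}(P),\\
\log(|z(y)|/y_0)-\tau\theta_0(\omega(y))-\tau\chi_0(\omega(y))\,|Y-Y(o)|^b&=0&&\text{in }X^k(\p P),\\
Y(o)&=0&&\text{in }\bR^m .
\end{align*}
The left sides are smooth in $(V,\lambda,\tau,\sigma,\eta_\sigma)$ near $0$. By (X1), only the last term of the second line needs comment. The quotient $(Y-Y(o))/|\zeta|$ depends smoothly on the variables, as an element of the Banach algebra of functions whose dilates are uniformly bounded in $C^{k+m+1,1/2}(\{1\leq|\zeta|\leq2\})$. It is close to $\zeta/|\zeta|$, so it stays away from zero, where $|\cdot|^b$ is smooth. After a cutoff, multiplication by $|\zeta|^b$ maps this algebra into $X^k(\p P)$.

At $0$, the first two lines linearize to $(\Delta_P+2n)W-\lambda\cdot\psi$ and a non-vanishing multiple of $\p_\nu W$. The third line sends the Jacobi field $x_0x_i$ to the basis vector $e_i$. By Lemma~\ref{lem:model}(i) and (X2), the linearization is invertible, and the implicit function theorem gives $\mathcal V$. Since $Y(o)=0$, the function $u$ solves \eqref{eqn:LS}. So $u=\varphi_s$ by uniqueness.

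For $\tau=0$ and $\eta=0$, the $\sigma_i$-derivative of $u$ at $\sigma=0$ is a Jacobi field. Differentiating $Y(o)=0$ shows that it is $-x_0x_i$. Hence $DS_0(0)$ is invertible. For small $\tau$ and $\eta$, the map $S_\eta$ is $C^1$-close to $S_0$.
\end{proof}

Let $\mathcal G$ be any smooth Banach space valued function of $(\tau,\sigma,\eta_\sigma)$. As $\eta$ ranges over a small ball of $C^{\ell+1}$, the functions $\eta_\sigma$ stay in a compact subset of $C^\ell$, on which each derivative of $\mathcal G$ is bounded. Also $\|\p_\sigma^j\eta_\sigma\|_{C^\ell}\lesssim\|\eta\|_{C^{\ell+j}}$. The chain rule and interpolation give
\begin{equation}\label{eqn:tame}
\|\p_\sigma^j\,\mathcal G(\tau,\sigma,\eta_\sigma)\|\leq C_j(1+\|\eta\|_{C^{\ell+j}}).
\end{equation}
This applies to $S_\eta$. It also applies to $F_\eta\circ S_\eta$, because $\cE(\varphi_s)=\int_\tC e^{-\varphi_s}(1+\det D^2\varphi_s)$. By the standard estimates for inverses and compositions \cite[Part II]{Hamilton}, $F_\eta$ is smooth on a fixed ball, and
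\begin{equation}\label{eqn:Ftame}
\|F_\eta\|_{C^j}\leq C_j(1+\|\eta\|_{C^{\ell+j}}).
\end{equation}
In the same way, $\eta\mapsto F_\eta$ has bounded first and second derivatives from $C^{\ell+j+3}$ to $C^j$ on bounded sets. The function $F_\eta(s)$ is also jointly smooth in $s$, $\tau$ and any finite dimensional linear family of smooth $\eta$.

\subsection{Inverting the linearization}
Let $\dot\eta$ be supported in $O_{1/8}$. For small $\sigma$, formula \eqref{eqn:DF} becomes
\[
F_\eta'[\dot\eta](S_\eta(\sigma))=\int_{\bR^m}\cK_\eta(\sigma,\zeta)\,\dot\eta(\sigma+\zeta)\,d\zeta,\qquad \cK_\eta=J(\sigma,\zeta)\,e^{(m+1)\eta_\sigma}(1+2V)^{-n/2}.
\]
Here $V=\mathcal V(\tau,\sigma,\eta_\sigma)$, and $J$ is a fixed smooth function, supported in $O_{1/2}$ and positive on $O_{1/4}$. Define
\[
p_\eta(\sigma,\xi)=\int\cK_\eta(\sigma,\zeta)e^{i\zeta\cdot\xi}d\zeta,\qquad \mathrm{Op}(p)w(\sigma)=(2\pi)^{-m}\int e^{i\sigma\cdot\xi}p(\sigma,\xi)\widehat w(\xi)\,d\xi .
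\]
Then $F_\eta'[\dot\eta]\circ S_\eta=\mathrm{Op}(p_\eta)\dot\eta$. By (X3) and \eqref{eqn:tame},
\begin{equation}\label{eqn:symbol}
|\p_\sigma^jp_\eta(\sigma,\xi)|\leq C_j(1+\|\eta\|_{C^{\ell+j}})(1+|\xi|)^{-\mu}.
\end{equation}
Now fix a small $\tau>0$ and a small smooth $\eta_0$, and put $\sigma_0=S_{\eta_0}^{-1}(0)$.

\begin{lem}\label{lem:elliptic}
As $|\xi|\to\infty$ we have $p_{\eta_0}(\sigma_0,\xi)=q(\xi)+o(|\xi|^{-\mu})$, where $q$ is homogeneous of degree $-\mu$, and is smooth and nowhere zero on $\bR^m\setminus\{0\}$.
\end{lem}
\begin{proof}
Write $V=T+R$ near $o$. The functions $\rho^{-b-1}R(\rho\,\cdot)$ are precompact in $C^{k+m+2}_{\rm loc}$ of the punctured half-space. Let $R_0$ be a limit as $\rho\to0$. It satisfies $|D^jR_0|\lesssim|\zeta|^{b+1-j}$ for $j\leq k+m+2$.

Near $o$ we have $\cM(V)=0$, and $\cM$ has smooth coefficients. So the smooth function $\cM(T)$ is $O(|\zeta|^{b-1})$. Since $b$ is not an integer, it is in fact $o(|\zeta|^{b-1})$. The boundary condition near $o$ is $\log(|z(y)|/y_0)=\tau|Y|^b$, where $Y=M\zeta+O(|\zeta|^2)$ with $M$ invertible. Its left side, evaluated on $T$, is $o(|\zeta|^b)$ for the same reason. Passing to the limit gives
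\[
a^{ij}\p_{ij}R_0=0\ \text{ in the half-space},\qquad\beta\cdot\nabla R_0=\tau|M\zeta|^b\ \text{ on its boundary},
\]
where $(a^{ij})$ is a constant positive definite matrix and $\beta$ is a constant oblique vector.

Take the Fourier transform in the tangential variables, away from $\xi=0$. Polynomial growth selects the exponential that decays in the normal variable. So the trace of $R_0$ satisfies
\[
\kappa(\xi)\widehat{R_0}(\xi)=\tau\,\widehat{|M\zeta|^b}(\xi)=c\,\tau\,|M^{-T}\xi|^{-b-m}.
\]
Here $\kappa$ is smooth and $1$-homogeneous, and $\operatorname{Re}\kappa\neq0$ by obliqueness. Also $c\neq0$, since $b$ is not an even integer. Thus, away from $0$, the function $\widehat{R_0}$ is smooth, nowhere zero, homogeneous of degree $-\mu$, and the same for every limit $R_0$.

Finally, $\cK_{\eta_0}(\sigma_0,\zeta)=H(\zeta,V)$ with $H$ smooth and $\p_VH\neq0$ at $o$. The term $H(\zeta,T)$ has a rapidly decreasing Fourier transform. The rescalings of $H(\zeta,V)-H(\zeta,T)$ converge to a fixed non-zero multiple of $R_0$. By the splitting in (X3) and dominated convergence, their Fourier transforms converge uniformly on $\{|\xi|=1\}$. This proves the lemma.
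\end{proof}

Let $|\cdot|_j$ denote the norm of the Sobolev space $H^j$.

\begin{prop}\label{prop:inverse}
There is an integer $d$, depending only on $n$ and $k$, with the following property. For $\tau,\eta_0$ as above, there are a ball $B\subset\bR^m$ about $0$ and $\delta>0$ such that, for smooth $\eta$ with $|\eta-\eta_0|_{d}<\delta$, the map $F_\eta'$ has a linear right inverse $\mathcal I_\eta:C^\infty(\ol B)\to C_c^\infty(O_{1/8})$ satisfying
\[
|\mathcal I_\eta h|_j\leq C_j\big(|h|_{j+d}+|\eta|_{j+d}\,|h|_d\big)\qquad\text{for all }j .
\]
\end{prop}
\begin{proof}
Cut off the inverse Fourier transform of a smooth function that equals $1/q$ for $|\xi|\geq1$. This gives a distribution $E$, supported in $\{|\zeta|<1/32\}$, with $|\widehat E|\lesssim(1+|\xi|)^\mu$ and $\widehat Eq\to1$ at infinity. Put $A_\eta=p_\eta\widehat E-1$, multiplied by a fixed cutoff in $\sigma$ that equals $1$ near $\sigma_0$.

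If a symbol $A$ has fixed compact support in $\sigma$, then taking the Fourier transform in $\sigma$ gives
\begin{equation}\label{eqn:L2}
\|\mathrm{Op}(A)\|_{L^2\to L^2}\lesssim\sup_\xi\|A(\cdot,\xi)\|_{C^{m+1}} .
\end{equation}
Let $0\leq\chi_\rho\leq1$ be a cutoff that equals $1$ on $B_\rho(\sigma_0)$ and is supported in $B_{2\rho}(\sigma_0)$. Put $\cR_\eta=\chi_\rho\mathrm{Op}(A_\eta)\chi_\rho$.

We claim that $\cR_{\eta_0}\to0$ in operator norm on $L^2$ as $\rho\to0$. Write
\[
A_{\eta_0}(\sigma,\xi)=A_{\eta_0}(\sigma_0,\xi)+(\sigma-\sigma_0)\cdot A'(\sigma,\xi).
\]
By \eqref{eqn:symbol} and \eqref{eqn:L2}, the second term contributes $O(\rho)$. By Lemma~\ref{lem:elliptic}, the first term is a bounded Fourier multiplier that vanishes at infinity. Its product with a fixed cutoff is therefore compact, while $\chi_\rho\to0$ strongly. This proves the claim.

Fix $\rho$ with $\|\cR_{\eta_0}\|\leq\frac14$. By Lemma~\ref{lem:smooth}, (X3) and \eqref{eqn:L2}, we have $\|\cR_\eta\|\leq\frac12$ for $\eta$ close to $\eta_0$ in $C^{\ell+m+2}$. In a commutator of $\cR_\eta$ with $\p_\sigma$, the derivative falls on $\chi_\rho$ or on the symbol. So the $j$-fold commutators have norm at most $C_j(1+\|\eta\|_{C^{\ell+m+1+j}})$ on $L^2$. For $g\in H^\infty$, difference quotients show that $w=(1+\cR_\eta)^{-1}g$ lies in $H^\infty$, and that
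\[
|w|_j\leq C_j\Big(|g|_j+\sum_{i<j}(1+\|\eta\|_{C^{\ell+m+1+j-i}})|w|_i\Big).
\]
By induction and interpolation, $|w|_j\leq C_j(|g|_j+\|\eta\|_{C^{\ell+m+1+j}}|g|_0)$.

Choose $B$ so that $S_\eta^{-1}(\ol B)\subset B_\rho(\sigma_0)$ for all $\eta$ near $\eta_0$. Given $h$ on $B$, extend it by a fixed operator that is bounded on every $H^j$. Take $g=\chi_\rho\cdot(h\circ S_\eta)$ and $\dot\eta=E*(\chi_\rho w)$. On $B_\rho(\sigma_0)$ we have
\[
\mathrm{Op}(p_\eta)\dot\eta=w+\cR_\eta w=h\circ S_\eta ,
\]
so $F_\eta'[\dot\eta]=h$ on $B$. Set $\mathcal I_\eta h=\operatorname{Re}\dot\eta$. The estimate follows from \eqref{eqn:tame} for $S_\eta$ and Sobolev embedding. The number of derivatives lost depends only on $\ell$, $m$ and $\mu$.
\end{proof}

\subsection{The Nash-Moser argument}
We use the following form of the Nash-Moser theorem.

\begin{theorem}[Saint Raymond \cite{SR}]\label{thm:NM}
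For each integer $d\geq1$ there is $N\geq2d$ with the following property. Let $B\subset\bR^m$ be a ball, and let $G$ be a $C^2$ map from a neighborhood of $\{w\in H^\infty(\bR^m):|w|_{3d}\leq\delta\}$ to $H^\infty(B)$. Suppose that on this set $G'(w)$ has a right inverse $\mathcal I(w)$, and that for $j\geq d$,
\begin{gather*}
|G(w)|_j\leq C_j(1+|w|_{j+d}),\qquad|\mathcal I(w)h|_j\leq C_j(|h|_{j+d}+|w|_{j+d}|h|_{2d}),\\
|G'(w)w_1|_{2d}\leq C|w_1|_{3d},\qquad|G''(w)(w_1,w_2)|_{2d}\leq C|w_1|_{3d}|w_2|_{3d}.
\end{gather*}
If $|G(0)|_{2d}$ is small in terms of $\delta$, $C$ and the $C_j$ with $j\leq N$, then $G(w)=0$ for some $w\in H^\infty$ with $|w|_{3d}\leq\delta$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:prescribe}]
Take $d=d(n,k)$ large enough for Proposition~\ref{prop:inverse}, and for \eqref{eqn:Ftame} and the bounds following it, stated in Sobolev norms. Let $N$ be given by Theorem~\ref{thm:NM}, and then fix $a$ by Lemma~\ref{lem:model}. This determines $\tQ_0$.

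We first make the reduced energy flat to order $N$ at the origin. For $\tau=0$ and $\eta=0$, the functions $\varphi_s$ are the $\varphi^v$, and $v\mapsto s$ is a local diffeomorphism fixing $0$. In particular $F$ is constant. By \eqref{eqn:DF} and Lemma~\ref{lem:model}(ii), the linear map
\[
\dot\eta\mapsto\big(\p_s^IF'[\dot\eta](0)\big)_{1\leq|I|\leq N}
\]
restricts to an isomorphism on some finite dimensional subspace of $C_c^\infty(O_{1/2})$. By the implicit function theorem, for every small $\tau>0$ there is $\eta_0$ in this subspace, tending to $0$ with $\tau$, such that
\[
F_{\eta_0}(s)=F_{\eta_0}(0)+O(|s|^{N+1}).
\]
Fix $\tau$ so small that all pairs $(\tQ_\eta,\tQ_{\tau\theta})$ with $\eta$ near $\eta_0$ and supported in $O_{1/2}$ are $\eps$-close and strongly oblique. Then take $B$ from Proposition~\ref{prop:inverse}.

Let $\chi_1\in C_c^\infty(B_2)$ equal $1$ on $B_1$. For a new small parameter $\rho$, put
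\[
f_\rho(s)=F_{\eta_0}(s)+\chi_1(s/\rho)\big(F_{\eta_0}(0)-F_{\eta_0}(s)+\rho^{N+1}f(s/\rho)\big).
\]
Then $\|f_\rho-F_{\eta_0}\|_{C^N}=O(\rho)$. Let $\chi_2\in C_c^\infty(O_{1/2})$ equal $1$ on $O_{1/8}$, and define
\[
G(w)=(F_{\eta_0+\chi_2w}-f_\rho)|_B .
\]
For small $\delta$ the hypotheses of Theorem~\ref{thm:NM} hold. The constants $\delta$, $C$ and $C_j$ for $j\leq N$ are independent of $\rho$, and $|G(0)|_{2d}\to0$ as $\rho\to0$. So for small $\rho$ there is a smooth $\eta$ near $\eta_0$, supported in $O_{1/2}$, with $F_\eta=f_\rho$ on $B$. On $\{|s|\leq\rho\}$ this function equals $F_{\eta_0}(0)+\rho^{N+1}f(s/\rho)$.
\end{proof}

\section{Non-unique blow-ups}\label{sec:main}

Let $m=n-2\geq2$, and scale $\Gamma$ so that it lies in $B_{1/2}\subset\bR^{m-1}$. Since $\Gamma$ is compact and connected, there are points $q_i\in\Gamma$ with $|q_{i+1}-q_i|\to0$ such that every tail of the sequence is dense in $\Gamma$. Put $c(2^{-i})=q_i$, and interpolate along segments using a fixed smooth step function. This gives a smooth curve $c:(0,\infty)\to B_{1/2}$ with $|c^{(j)}(y)|\leq C_jy^{-j}$, whose limit set as $y\to0$ is $\Gamma$. For $s=(y,w)\in\bR\times\bR^{m-1}$ define
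\[
Z=y^{-6}|w-c(y)|^2,\qquad f(s)=\begin{cases}-e^{-1/y}(1+Z)&\text{if }y>0,\\0&\text{if }y\leq0.\end{cases}
\]
The function $f$ is smooth.

\begin{lem}\label{lem:curve}
Let $s(t)$, $t\geq0$, be a $C^1$ curve that starts at $(\frac14,c(\frac14))$ and satisfies $|\dot s-\nabla f(s)|\leq\frac12|\nabla f(s)|$ whenever $|s|<1$. Then the curve stays in $B_1$, and its limit set as $t\to\infty$ is $\{0\}\times\Gamma$.
\end{lem}
\begin{proof}
While $|s|<1$ we have $\frac d{dt}f\geq\frac12|\nabla f|^2$, so $e^{-1/y}\leq|f|\leq e^{-4}$ and $y\leq\frac14$. Also $|\dot y|\lesssim y$, so $y$ remains positive. For $y>0$,
\[
-e^{1/y}\nabla f=\nabla Z+(1+Z)y^{-2}e_1 .
\]
On $\{Z=1\}$ we have $|\nabla Z|\geq2y^{-3}$. So there the angle between $\nabla f$ and $-\nabla Z$ is at most $\arcsin\frac14$. The angle between $\dot s$ and $\nabla f$ is at most $\pi/6$. Hence $\dot Z<0$ on $\{Z=1\}$, and the curve remains for all time in $\{0<y\leq\frac14,\ Z\leq1\}\Subset B_1$.

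The function $f$ has no critical points with $y>0$. Indeed $\nabla_wf=0$ forces $Z=0$ and $\nabla Z=0$, and then $\p_yf\neq0$. It follows that $f(s(t))\to0$, and so $y\to0$. Since $y$ passes through every small positive value and $|w-c(y)|\leq y^3$, the limit set is $\{0\}\times\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:prescribe} to this $f$, with $\eps$ small. Let $V$ be given by Proposition~\ref{prop:flow}(ii), with $s_0=\rho(\frac14,c(\frac14))$. After a linear change of time, $s(t)/\rho$ satisfies the hypothesis of Lemma~\ref{lem:curve}. So $|s(t)|<\rho<\eps/2$ for all $t\geq0$, and $V$ solves the equation for $t\geq0$.

After rescaling, we obtain a convex function $u$ on $\ol\tC\cap B_2$ with $u(0)=0$, $\nabla u(0)=0$ and
\[
\det D^2u=1,\qquad\nabla u(\p\tC\cap B_2)\subset\p\tC',\qquad|D^2u-I|+|x||D^3u|\lesssim\eps .
\]
The map $T=\nabla u$ is injective and close to the identity. By invariance of domain and connectedness, its image covers $\p\tC'\cap B_{3/2}$, and $T(\tC\cap B_2)\cap B_{3/2}=\tC'\cap B_{3/2}$. Put $\Omega=\tC\cap B_1$. Then
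\[
\Omega':=T(\Omega)=\{y\in\tC'\cap B_{3/2}:|T^{-1}y|^2<1\}.
\]
The Hessian of $|T^{-1}y|^2$ is $2I+O(\eps)$, so $\Omega'$ is convex. It agrees with $\tC'$ near the origin. By Brenier's theorem, $T$ is the optimal map from $\Omega$ to $\Omega'$. This proves (i), after renaming $\eps$.

As $t\to\infty$ we have $\|V-\Psi(s(t))\|_t\lesssim|\nabla F(s(t))|\to0$. So the blow-ups of $u$ are exactly the functions $\varphi_s$ with $s\in\{0\}\times\rho\Gamma$. The map $s\mapsto\varphi_s$ is continuous and injective, which proves (ii).

Finally, suppose that $\varphi_{s'}$ is a multiple of $\varphi_s\circ A$, with $A\tC=\tC$. Then $A^T$ preserves $\tC'$, and the multiple is determined by the equation $\det D^2\varphi_{s'}=1$. There are only countably many such $A$ modulo scalars, which proves (iii).
\end{proof}

\section{Polyhedral cones}\label{sec:polytope}

For $\alpha,\beta>0$ put $\tC_{\alpha,\beta}=\{x\in\bR^3_+:x_3<\alpha x_1+\beta x_2\}$, so that $\tC=\tC_{1,1}$. Replacing a potential by its composition with a positive diagonal matrix of determinant one turns the pair $(\tC,\tC)$ into a pair $(\tC_{\alpha,\beta},\tC_{1/\alpha,1/\beta})$. It does not change $\Theta$.

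\begin{lem}\label{lem:gap}
There is $\delta>0$ such that every solution of \eqref{eqn:HOT} on $(\tC,\tC)$ satisfies $|\{\varphi\leq\frac12\}|\leq\frac18|B_1|-\delta$.
\end{lem}
\begin{proof}
Put $A=\{\varphi\leq\frac12\}$ and $A'=\nabla\varphi(A)=\{\varphi^*\leq\frac12\}$. Then $|A|=|A'|$, and $\la x,y\rg\leq1$ on $A\times A'$. Let $L$ be the convex hull of $A$ and its images under all changes of sign of the coordinates. Since $A$ and $A'$ lie in $\bR^3_+$, the set $A'$ lies in the polar body $L^\circ$. The Blaschke-Santal\'o inequality gives
\[
64|A||A'|\leq|L||L^\circ|\leq|B_1|^2 .
\]

Suppose that $|A|\to\frac18|B_1|$ along a sequence of solutions. After diagonal changes of variables, the John ellipsoid of $L$ is a ball. Then $L$ and $L^\circ$ lie between two fixed balls. Since $A$ and $A'=\nabla\varphi(A)$ are uniformly bounded, $\varphi$ and $\varphi^*$ are uniformly comparable to $|\cdot|^2$ on their cones.

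Both inequalities above are asymptotically equalities, so $(L\cap\bR^3_+)\setminus A$ and $(L^\circ\cap\bR^3_+)\setminus A'$ have measure tending to zero. Hence both cones exhaust the orthant in measure, which means that $\max(\alpha,\beta)\to\infty$ and $\min(\alpha,\beta)\to0$. By symmetry we may assume that $\alpha\to\infty$ and $\beta\to0$.

We now use an identity of the same type as the moment map obstruction in \cite{CFT2}. Let $H=\mathrm{diag}(-1,1,0)$. The divergence theorem and the change of variables $y=\nabla\varphi(x)$ give
\[
\int_{\p\tC_{\alpha,\beta}}e^{-\varphi}\la Hx,\nu\rg=-\int_{\tC_{\alpha,\beta}}e^{-\varphi}\la Hx,\nabla\varphi\rg=\int_{\p\tC_{1/\alpha,1/\beta}}e^{-\varphi^*}\la Hy,\nu\rg .
\]
The faces in the coordinate planes contribute nothing. On the remaining faces the identity reads
\[
\frac1\alpha\iint_{x_3>\beta x_2>0}(x_3-2\beta x_2)\,e^{-\varphi}\,dx_2dx_3=\beta\iint_{y_3>y_1/\alpha>0}\Big(\frac{2y_1}\alpha-y_3\Big)e^{-\varphi^*}dy_1dy_3 .
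\]
Far along the sequence, the left side is positive and the right side is negative. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polytope}]
The two polytopes are mirror images, so they have equal volume. Let $x\in\ol\Omega$ be the point with $\nabla u(x)=0$. Then
\[
\la\nabla u(x)-\nabla u(0),x\rg=-\la\nabla u(0),x\rg\leq0,
\]
since both domains lie in the orthant. Strict convexity gives $x=0$.

Composing $u$ with $\mathrm{diag}(j,1/j,1)$ gives the potential of the optimal map from $\tC_{j,1/j}\cap(0,1)^3$ to $\tC_{1/j,j}\cap(0,1)^3$. Both domains converge to the unit cube as $j\to\infty$. By stability of optimal transport, these maps converge in measure to the identity. Hence $\Theta(\frac12)\to\frac18|B_1|$. By (F1), $\Theta(0+)>\frac18|B_1|-\delta$ for large $j$. If $u$ were round, (F2) would give a solution of \eqref{eqn:HOT} on $(\tC,\tC)$ that violates Lemma~\ref{lem:gap}.
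\end{proof}

\end{document}
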